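\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[breaklinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\codim}{codim}

\title{Tensor Rank and Multiplicative Complexity:\\ Lower Bounds Beyond Substitution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Alexeev, Forbes and Tsimerman constructed explicit $n\times n\times n$ tensors of rank $3n-O(\lg n)$ over every field. Rank counts the multiplications in a \emph{bilinear} circuit, and passing to general circuits loses a factor of two.

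We prove a larger bound that holds for general circuits. We give field-independent explicit 0/1 tensors of size $[n]^3$ such that every algebraic circuit for the associated bilinear map uses at least $(3+\sqrt2-o(1))n$ non-scalar multiplications and divisions. For quadratic maps with $N$ inputs and $M$ outputs we obtain $2N+M-o(N)$, while the substitution method stops at $N+M$.

We also double the leading constant for tensors of higher order. For each odd $d\ge5$ we give field-independent explicit 0/1 tensors of size $[n]^d$ and rank at least $(4-o(1))n^{\lfloor d/2\rfloor}$.
\end{abstract}
\maketitle

\section{Introduction}

An algebraic circuit computes polynomials from variables and field constants by arithmetic operations. A standard way to measure its cost is to make linear combinations free and count the remaining multiplications and divisions. The least cost of computing a list $Q$ of polynomials is its \emph{multiplicative complexity} $\mult(Q)$. A generic list of $n$ quadratic forms in $n$ variables has multiplicative complexity $\Omega(n^2)$, but for explicit lists only linear lower bounds are known. The study of this problem starts from the following normal form.

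\begin{thm*}[Strassen~\cite{strassen}, see also {\cite[Chapter 14]{bcs}}]
Let $Q$ be a list of quadratic forms over an infinite field. Then $\mult(Q)$ is the least $r$ for which there are linear forms $f_l,g_l$ such that every member of $Q$ is a linear combination of $f_1g_1,\ldots,f_rg_r$.
\end{thm*}

A tensor $T:[n]^3\to\F$ defines the $n$ bilinear forms $\sum_{i,i'}T(i,i',\cdot)x_iy_{i'}$, and we write $\mult(T)$ for their multiplicative complexity. If each $f_l$ may involve only $x$ and each $g_l$ only $y$, the least $r$ is the \emph{tensor rank} of $T$. General circuits can mix the two sets of variables, as Winograd's inner product algorithm~\cite{winograd} does, and the general comparison is
\begin{equation}\label{eq:compare}
\tfrac12\rank(T)\le\mult(T)\le\rank(T).
\end{equation}
A lower bound on $\mult(T)$ is therefore stronger than the same bound on $\rank(T)$. The rank of tensors of higher order is also of interest, as Raz~\cite{raz} showed that strong enough bounds on it imply formula lower bounds.

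\section{Prior Work}

Alexeev, Forbes and Tsimerman~\cite{aft} constructed, for odd $d$, explicit 0/1 tensors of size $[n]^d$ and rank at least $2n^{\lfloor d/2\rfloor}+n-O(d\lg n)$ over every field. Weitz~\cite{weitz} obtained a similar leading term. The proofs use the substitution method, which removes one multiplication for each input or output that it gives up. That method also applies to general circuits, but it cannot prove more than the number of inputs plus outputs. For a tensor of size $[n]^3$ this is $3n$.

Over $\F_2$, Brown and Dobkin~\cite{bd} used coding theory to show that polynomial multiplication has rank at least $3.52n$. For $q\times q$ matrix multiplication, where $n=q^2$, Landsberg~\cite{l14} proved rank $3n-o(n)$ over $\mathbb{C}$, and Bl\"aser's bound~\cite{blaser} on multiplicative complexity is $2n+o(n)$.

A second method is that of Koszul flattenings, due to Landsberg and Ottaviani~\cite{lo}. It gives explicit tensors of border rank about $2n$~\cite{l15,dm}. Combining it with substitution, Landsberg and Micha\l ek~\cite{lm} reached border rank $2.02n$, and Lovitz~\cite{lovitz} recently reached $3n-o(n)$, both over $\mathbb{C}$. Linear flattenings are subject to barriers~\cite{egow}, and Lovitz showed that over $\mathbb{C}$ they cannot prove more than $2n-1$. He asked for explicit tensors whose border rank, or even rank, exceeds $3n$. We know of no earlier bound for general circuits over arbitrary fields that exceeds the number of inputs plus outputs of an explicit quadratic map by a constant factor.

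\section{Our Results}

Our main result improves the order-3 bound of~\cite{aft} in both the constant and the model.

\begin{thm*}[Corollary~\ref{cor:bilinear}]
There are explicit 0/1 tensors $T_n$ of size $[n]^3$ such that, over every field, $\mult(T_n)\ge(3+\sqrt2-o(1))n$.
\end{thm*}

To deduce this from \eqref{eq:compare}, one would need explicit tensors of rank above $8.8n$. If the forms need not be bilinear, each input can be made to cost two multiplications.

\begin{thm*}[Corollary~\ref{cor:quadratic}]
Fix $\delta>0$. For $N^\delta\le M\le N^{2-\delta}$ there is an explicit list $Q$ of $M$ quadratic forms in $N$ variables, with 0/1 coefficients, such that $\mult(Q)\ge2N+M-o(N)$ over every field.
\end{thm*}

The hard part of these constructions has only $n^{o(1)}$ outputs, so it can be reshaped into a tensor of any fixed odd order.

\begin{thm*}[Corollary~\ref{cor:odd}]
Fix an odd $d\ge5$. There are explicit 0/1 tensors of size $[n]^d$ with rank at least $(4-o(1))n^{\lfloor d/2\rfloor}$ over every field.
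\end{thm*}

Section~\ref{sect:local} gives the construction, which has two properties. First, the outputs are spanned by an irreducible family of low-rank forms. After a small restriction of the inputs, generic members of this family become linear relations involving all products of the circuit. If there are few products, these relations force certain Koszul-type maps to have large kernels. Second, the outputs expand subspaces, even after tensoring with an auxiliary space. This prevents the kernels from being large in two complementary degrees. Section~\ref{sect:ext} states the facts about exterior algebras that we need, and Section~\ref{sect:lb} plays the two properties against each other. Our maps are built from the circuit and not from the tensor, so the barriers for flattenings do not apply.

The exterior algebra enters as in~\cite{lo}. The use of Sylvester's rank inequality on the factors of a flattening is close in spirit to Landsberg and Teitler~\cite{lt}. The expansion proof uses the leading-term argument of Dvir and Shpilka~\cite{ds}. It also uses the principle that a nearly invariant subspace is near an invariant one (see Bergman and Lenstra~\cite{bl}, and Kazhdan and Polishchuk~\cite{kp}).

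Our bounds remain linear in the case of order 3, and a super-linear bound is still open. We also do not reach $2N+M$ for bilinear maps, and we prove nothing about border rank or about even $d$.

\section{Definitions and Notation}

We write $[n]=\{1,\ldots,n\}$ and $\lg=\log_2$. A tensor of size $[n]^d$ is a function $T:[n]^d\to\F$. It is \textbf{simple} if it is a product of $d$ functions of one coordinate each, and $\rank(T)$ is the least number of simple tensors with sum $T$. A family of tensors or of forms is \textbf{explicit} if one algorithm computes each coefficient from its index in time polylogarithmic in the size.

Extending the field cannot increase rank or multiplicative complexity. We therefore assume throughout that $\F$ is infinite, and we use Strassen's normal form. The characteristic is arbitrary.

\begin{defn}
The \textbf{polar form} of a quadratic form $q$ is $\hat q(x,x')=q(x+x')-q(x)-q(x')$. The polar form of a product $fg$ of linear forms is thus $f(x)g(x')+g(x)f(x')$.
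\end{defn}

\begin{defn}
The \textbf{distance} between subspaces $X,Y$ of a finite-dimensional space is
\[\dist(X,Y)=\dim(X+Y)-\dim(X\cap Y)=2\dim(X+Y)-\dim X-\dim Y.\]
This is a metric, and invertible linear maps preserve it.
\end{defn}

\section{Locally-defined Tensors}\label{sect:local}

Our forms are built from matrices that read and rewrite a few bits of an index.

\begin{defn}
Let $b=2^j$ and $H=(\F^2)^{\otimes j}$, with basis $e_z$ for $z\in\{0,1\}^j$. An \textbf{elementary matrix} is specified by $i\in[j]$ and $s,s'\in\{0,1\}$. It sends $e_z$ to $0$ if $z_i\ne s$, and otherwise to $e_{z'}$, where $z'$ is $z$ with its $i$-th bit set to $s'$. Let $\cA_e$ be the list of the $(4j+1)^e$ products of $e$ matrices, each elementary or the identity. Put $E=\lfloor j^{2/3}\rfloor$. For a vector space $P$ and a subspace $U\subseteq H\otimes P$, put
\[U^{(e)}=\sum_{A\in\cA_e}(A\otimes1)U.\]
\end{defn}

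The list $\cA_e$ consists of 0/1 matrices, contains the identity, and is closed under transposition. The following lemma is proved in Appendix~\ref{app:local}.

\begin{lem}[Expansion]\label{lem:expand}
Fix $t$, and let $j$ be large enough in terms of $t$. Let $\dim P\le t$ and $U\subseteq H\otimes P$. Then there are $e\le E$ and a subspace $P_0\subseteq P$ with
\[\dist(U^{(e)},H\otimes P_0)\le 4tb/j.\]
Moreover, every linear map $\psi:P\to P$ with $(1\otimes\psi)U\subseteq U$ satisfies $\psi P_0\subseteq P_0$.
\end{lem}

\begin{defn}
Let $k\ge2$. Take $km$ \textbf{blocks} of variables $x_u\in H$, for $u\in[km]$, and give block $u$ the \textbf{color} $\lceil u/m\rceil$. Let $Q_{k,m,j}$ be the list of forms
\[x_u^{\mathsf T}Ax_v\qquad(u<v\text{ of different colors},\ A\in\cA_E).\]
Its input space is $V=V_1\oplus\cdots\oplus V_k$, where $V_c$ consists of the blocks of color $c$.
\end{defn}

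For $k=2$ the forms are bilinear, so $Q_{2,m,j}$ is a tensor of size $[mb]\times[mb]\times[m^2(4j+1)^E]$.

\begin{thm}\label{thm:main}
Fix $k\ge2$ and let $N=kmb$. As $\min(m,j)\to\infty$, uniformly in the field,
\begin{enumerate}
\item $\mult(Q_{k,m,j})\ge\bigl(1+\sqrt{1-1/k}-o(1)\bigr)N$;
\item $\rank(Q_{2,m,j})\ge(4-o(1))mb$.
\end{enumerate}
\end{thm}

The proof is in Section~\ref{sect:lb}. To apply the theorem at a size $n$, put
\[j(n)=\lfloor\lg n\rfloor-\lfloor\lg\lfloor\lg n\rfloor\rfloor.\]
Then $b=\Theta(n/\lg n)$, so $n-o(n)$ variables form $\Theta(\lg n)$ blocks with $o(n)$ variables left over, and there are $n^{o(1)}$ forms. A coefficient is found by following one bit string through $E$ matrices, so the forms are explicit. The unused outputs are filled by the usual substitution argument.

\begin{lem}\label{lem:outputs}
Let $Q'$ consist of $Q$ together with $h$ linearly independent quadratic forms in new variables. Then $\mult(Q')\ge\mult(Q)+h$.
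\end{lem}
\begin{proof}
Let $r$ products span a space containing $Q'$. Setting the new variables to zero is a linear map on this space, with kernel of dimension at least $h$. Its image contains $Q$ and is spanned by products, hence by at most $r-h$ of them.
\end{proof}

\begin{cor}\label{cor:bilinear}
There are explicit 0/1 tensors $T_n$ of size $[n]^3$ with $\mult(T_n)\ge(3+\sqrt2-o(1))n$ over every field.
\end{cor}
\begin{proof}
Take $Q_{2,m,j}$ with $j=j(n)$ and $m=\lfloor(n-\lceil\sqrt n\rceil)/b\rfloor$. Add $\lceil\sqrt n\rceil$ new variables to each color, and pad each color to $n$ variables. Let the remaining $n-n^{o(1)}$ outputs be distinct products of two new variables of different colors. Theorem~\ref{thm:main}(1) and Lemma~\ref{lem:outputs} give the bound $(1+1/\sqrt2)\cdot2n+n-o(n)$.
\end{proof}

\begin{cor}\label{cor:quadratic}
Fix $\delta>0$. For $N^\delta\le M\le N^{2-\delta}$ there is an explicit list $Q$ of $M$ quadratic forms in $N$ variables, with 0/1 coefficients, such that $\mult(Q)\ge2N+M-o(N)$ over every field.
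\end{cor}
\begin{proof}
Reserve $2\lceil\sqrt M\rceil=o(N)$ variables, and divide the others into blocks with $j=j(N)$. Take the forms $x_u^{\mathsf T}Ax_v$ for all $u<v$ and $A\in\cA_E$. For each fixed $k$, this list contains a copy of $Q_{k,m,j}$ on all but fewer than $k$ blocks. Its multiplicative complexity is therefore at least $(2-o(1))N$. Let the other $M-N^{o(1)}$ outputs be distinct products of two reserved variables, and apply Lemma~\ref{lem:outputs}.
\end{proof}

\begin{cor}\label{cor:odd}
Fix $d=2h+1\ge5$. There are explicit 0/1 tensors of size $[n]^d$ with rank at least $(4-o(1))n^h$ over every field.
\end{cor}
\begin{proof}
Take $Q_{2,m,j}$ with $j=j(n^h)$ and $m=\lfloor n^h/b\rfloor$. For large $n$ it has at most $n$ outputs, so it can be padded to size $[n^h]\times[n^h]\times[n]$. As in~\cite{aft}, read each of the first two indices as $h$ digits in base $n$. A simple tensor of order $d$ remains simple when the digits are grouped again, so the rank does not decrease. Apply Theorem~\ref{thm:main}(2).
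\end{proof}

\section{Weighted Dimension in the Exterior Algebra}\label{sect:ext}

Let $\Lambda=\bigoplus_{p=0}^\kappa\Lambda_p$ be the exterior algebra of $\F^\kappa$, with the product written by juxtaposition. For non-zero $\alpha\in\Lambda_1$, multiplication by $\alpha$ has kernel $\alpha\Lambda$. A graded one-sided ideal of $\Lambda$ is two-sided.

\begin{defn}
For a space $X$ graded in degrees $0,\ldots,\kappa$, and $\mu\in[0,1]$, its \textbf{weight} is
\[|X|_\mu=\sum_p\mu^p(1-\mu)^{\kappa-p}\dim X_p.\]
For a graded ideal $J$ and non-zero $\alpha\in\Lambda_1$, put $h_\alpha(J)=|J\cap\alpha\Lambda|_\mu-|\alpha J|_\mu\ge0$.
\end{defn}

Thus $|\Lambda|_\mu=1$ and $|X|_\mu\le\dim X$. We grade a dual space $X^*$ by placing $X_p^*$ in degree $p$. The next two lemmas are proved in Appendix~\ref{app:ext}. The first says that multiplication by a typical basis vector is nearly exact on any ideal.

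\begin{lem}\label{lem:exact}
Let $0<\mu\le1/2$, and let $J'\subseteq J$ be graded ideals.
\begin{enumerate}
\item The average of $h_\alpha(J)$ over any basis of $\Lambda_1$ is at most $1/\sqrt\kappa$.
\item For non-zero $\alpha\in\Lambda_1$,
\[|J/(J'+\alpha J)|_\mu\le(1-\mu)|J/J'|_\mu+\mu h_\alpha(J)+(1-\mu)h_\alpha(J').\]
\end{enumerate}
\end{lem}

The second transfers solutions of a linear system from $\Lambda$ to the dual of an ideal. For a linear form $w$ on $Y$ and $\xi\in Y\otimes P$, we write $w(\xi)\in P$ for the contraction.

\begin{lem}\label{lem:transfer}
Let $w_l$ be linear forms on a space $Y$, let $\alpha_l\in\Lambda_1$, and let $J$ be a graded ideal. Put
\begin{align*}
K&=\{\xi\in Y\otimes\Lambda:\ \alpha_lw_l(\xi)=0\text{ for all }l\},\\
D&=\{\eta\in Y\otimes J^*:\ w_l(\eta)\text{ vanishes on }\alpha_lJ\text{ for all }l\}.
\end{align*}
Then $|D|_\mu\ge|J|_\mu\,|K|_{1-\mu}$ for $0<\mu<1$.
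\end{lem}

\section{Lower Bounds}\label{sect:lb}

In this section $Q=Q_{k,m,j}$ and $N=kmb$. The integers $k$ and $\kappa$ are fixed, and $o(N)$ denotes a quantity that is $O_{k,\kappa}(N/j+N/\sqrt m)$.

\subsection{Relations among the Products}

We first restrict a small circuit so that its products satisfy $\kappa$ relations in general position.

\begin{lem}\label{lem:normal}
Suppose that $Q$ lies in the span of at most $2N$ products of linear forms. Then there are a sublist $f_1g_1,\ldots,f_rg_r$ of these products, a subspace $W\subseteq V$ of codimension $o(N)$, and vectors $\alpha_1,\ldots,\alpha_r\in\F^\kappa$ such that:
\begin{enumerate}
\item on $W$, every form in $Q$ is a linear combination of the $f_lg_l$;
\item on $W$, we have $\sum_l\alpha_lf_lg_l=0$;
\item the $\alpha_l$ can be partitioned into bases of $\F^\kappa$;
\item the common kernel $Z\subseteq V$ of all the $f_l$ and $g_l$ has dimension $o(N)$.
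\end{enumerate}
If each of the original linear forms involves only one color, then $W=\bigoplus_c(W\cap V_c)$.
\end{lem}
\begin{proof}
\underline{(1)}: Start with $W=V$. We maintain identities $q=\sum_la_{l,q}f_lg_l$ on $W$ for all $q\in Q$, and write $a_l=(a_{l,q})_{q\in Q}$.

Suppose that a set $S$ of more than $N/\sqrt m$ indices has $\dim\operatorname{span}\{a_l:l\in S\}<\kappa$. Choose fewer than $\kappa$ forms $q_i\in Q$ whose columns span the column space of $(a_{l,q})_{l\in S,q\in Q}$. Subtracting a suitable combination of the $q_i$ from each $q$ removes all products indexed by $S$. Now shrink $W$ by setting one block of each $q_i$ to zero. Then the $q_i$ vanish on $W$, and the products in $S$ can be discarded. This happens at most $2\sqrt m$ times, at a total cost of at most $2\sqrt m\,\kappa b=o(N)$ dimensions.

When no such $S$ remains, greedily form disjoint groups of $\kappa$ indices whose $a_l$ are independent. At most $N/\sqrt m$ indices are left over. Discard these too, by imposing $f_l=0$ on $W$ for each of them.

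\underline{(2) and (3)}: For $i\in[\kappa]$ and scalars $\sigma_{i,u},\tau_{i,v,A}$, define
\[\phi_i=\sum_{u,v,A}\sigma_{i,u}\tau_{i,v,A}\,x_u^{\mathsf T}Ax_v,\qquad
\alpha_{l,i}=\sum_{u,v,A}\sigma_{i,u}\tau_{i,v,A}\,a_{l,(u,v,A)},\]
where the sums run over the indices of $Q$. Then $\phi_i=\sum_l\alpha_{l,i}f_lg_l$ on $W$. For each group, $\det(\alpha_{l,i})$ is a polynomial in $\sigma,\tau$. It is non-zero, since the scalars can be set to select any $\kappa$ columns of $(a_{l,q})$. As $\F$ is infinite, we can make all these determinants non-zero, which gives (3).

Now impose $\sum_{u\text{ of color }c}\sigma_{i,u}x_u=0$ on $W$ for all $i$ and $c$. This costs at most $\kappa kb=o(N)$ dimensions and makes every $\phi_i$ vanish, which gives (2).

\underline{(4)}: List the blocks so that their colors repeat cyclically, and pair consecutive ones. The sum $q$ of $x_u^{\mathsf T}x_v$ over the pairs is in the span of $Q$, and $\hat q$ has corank at most $b$. By (1), $Z\cap W$ is $\hat q$-orthogonal to $W$. So $\dim(Z\cap W)\le\codim W+b$, and $\dim Z=o(N)$.

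Under the hypothesis of the last assertion, each equation imposed on $W$ involves one color.
\end{proof}

Fix the data of Lemma~\ref{lem:normal}. For $l\in[r]$ put $w_l=f_l$, $w_{l+r}=g_l$ and $\alpha_{l+r}=\alpha_l$, and let $l\mapsto\bar l$ exchange $l$ and $l+r$. Passing to polar forms, for $x,x'\in W$ and $q\in Q$ we get
\begin{equation}\label{eq:polar}
\hat q(x,x')=\sum_{l=1}^{2r}a_{l,q}\,w_l(x)w_{\bar l}(x'),\qquad
\sum_{l=1}^{2r}\alpha_l\,w_l(x)w_{\bar l}(x')=0,
\end{equation}
where $a_{l+r,q}=a_{l,q}$. By Lemma~\ref{lem:exact}(1), every graded ideal $J$ satisfies
\begin{equation}\label{eq:hom}
\sum_{l=1}^{2r}h_{\alpha_l}(J)\le4N/\sqrt\kappa\qquad(0<\mu\le1/2).
\end{equation}
For a subspace $Y\subseteq W$, define its \textbf{Koszul kernel}
\[K(Y)=\{\xi\in Y\otimes\Lambda:\ w_l(\xi)\in\alpha_l\Lambda\text{ for all }l\in[2r]\}.\]
It is graded and closed under right multiplication by $\Lambda$.

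\subsection{Koszul Kernels: Lower Bounds}

The relations in \eqref{eq:polar} force the kernels to be large when there are few products.

\begin{lem}\label{lem:sylvester}
Let $W_1,W_2\subseteq W$ and $I\subseteq[2r]$. Suppose that for each $l\notin I$, the form $w_l$ vanishes on $W_1$ and $w_{\bar l}$ vanishes on $W_2$. Then for $0<\mu<1$,
\[\frac{\dim W_1-|K(W_1)|_\mu}{1-\mu}+\frac{\dim W_2-|K(W_2)|_{1-\mu}}{\mu}\le|I|.\]
\end{lem}
\begin{proof}
Let $X=\bigoplus_{l\in I}\Lambda/\alpha_l\Lambda$ and $p+p'=\kappa-1$. The spaces $X_p$ and $X_{p'}$ have dimension $|I|\binom{\kappa-1}p$, and $(\omega,\omega')\mapsto\sum_l\alpha_l\omega_l\omega'_l\in\Lambda_\kappa$ is a perfect pairing between them. Map $W_1\otimes\Lambda_p$ to $X_p$ by $\xi\mapsto(w_l(\xi))_l$, and map $W_2\otimes\Lambda_{p'}$ to $X_{p'}$ by $\xi\mapsto(w_{\bar l}(\xi))_l$. The kernels are $K(W_1)_p$ and $K(W_2)_{p'}$. The images are orthogonal by the second identity in \eqref{eq:polar}. Hence
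\[\dim\frac{W_1\otimes\Lambda_p}{K(W_1)_p}+\dim\frac{W_2\otimes\Lambda_{p'}}{K(W_2)_{p'}}\le|I|\binom{\kappa-1}p.\]
Multiply by $\mu^p(1-\mu)^{p'}$ and sum over $0\le p\le\kappa-1$. Both quotients vanish in degree $\kappa$, so this gives the claim.
\end{proof}

\subsection{Koszul Kernels: Upper Bounds}

We now use expansion to show that a kernel of noticeable weight at $\mu$ limits the kernels at $1-\mu$.

\begin{prop}\label{prop:upper}
Let $W_1,W_2\subseteq W$. There is a graded ideal $J$ such that, for $0<\mu\le1/2$,
\begin{align}
|K(W_1)|_\mu&\le N|J|_\mu+o(N),\label{eq:first}\\
|J|_\mu\,|K(W_2)|_{1-\mu}&\le\theta N|J|_\mu+4(k+1)N/\sqrt\kappa+o(N),\label{eq:second}
\end{align}
where $\theta=(1-\mu)/k$. If $W_1\subseteq V_c$ and $W_2\subseteq V_{c'}$ for colors $c\ne c'$, one may take $\theta=0$.
\end{prop}
\begin{proof}
Put $t=2^\kappa$ and $\epsilon=4t/j$. Weights without a subscript are taken at $\mu$.

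\underline{Choosing $J$}: Start with $K=K(W_1)$. For each block $u$, let $U_u\subseteq H\otimes\Lambda$ be the projection of $K$ to that block, and let $J_u$ be the smallest subspace with $U_u\subseteq H\otimes J_u$. Since $K$ is a graded right submodule, $J_u$ is a graded ideal. Apply Lemma~\ref{lem:expand} to $U_u$ with $P=J_u$. The resulting $P_0$ is preserved by the projections to each degree and by right multiplications, so it is a graded ideal as well.

If $P_0\ne J_u$ for some $u$, replace $K$ by $\{\xi\in K:\xi_u\in H\otimes P_0\}$ and start again. This is still a graded right submodule. As $U_u\subseteq U_u^{(e)}$, its dimension has dropped by at most $\epsilon b$. Each replacement decreases $\sum_u\dim J_u\le kmt$, so the total drop is at most $t\epsilon N=o(N)$. When the process ends,
\begin{equation}\label{eq:full}
U_u^{(E)}\text{ has codimension at most }\epsilon b\text{ in }H\otimes J_u\text{, for every }u.
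\end{equation}
Put $J=\sum_uJ_u$. Then $K\subseteq W_1\otimes J$, which proves \eqref{eq:first}.

Let $J^c$ be the sum of the $J_u$ of color $c$, and let $\bar J^c$ be the sum of those of all other colors. For each $c$ choose at most $t$ blocks of color $c$ whose ideals sum to $J^c$. Call these blocks \emph{marked}.

\underline{Passing to $J^*$}: Let $D\subseteq W_2\otimes J^*$ be as in Lemma~\ref{lem:transfer}, so that $|D|\ge|J|\,|K(W_2)|_{1-\mu}$. Let $D'$ consist of those $\eta\in D$ for which $w_l(\eta)$ vanishes on all of $J\cap\alpha_l\Lambda$, for every $l$. By \eqref{eq:hom},
\[|D|\le|D'|+4N/\sqrt\kappa.\]

\underline{Using expansion}: Extend each polar form $\hat q$ to $(V\otimes J)\times(V\otimes J^*)$ using the pairing of $J$ with $J^*$. Let $\xi\in K$ and $\eta\in D'$. Then $w_l(\xi)\in J\cap\alpha_l\Lambda$, and $w_{\bar l}(\eta)$ vanishes on this space. The first identity in \eqref{eq:polar} therefore gives
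\[\xi_u^{\mathsf T}A\eta_v+\eta_u^{\mathsf T}A\xi_v=0\]
for all $A\in\cA_E$ and all $u,v$ of different colors. The order of $u$ and $v$ does not matter, since $\cA_E$ is closed under transposition.

Impose $\eta_u=0$ on $D'$ for all marked $u$. This costs at most $kt^2b=o(N)$ dimensions. If $u$ is marked and $v$ has another color, then $\eta_v$, viewed as a functional on $H\otimes J$, now vanishes on $U_u^{(E)}$. By \eqref{eq:full}, at most $\epsilon b$ further conditions make it vanish on $H\otimes J_u$. Over all pairs $u,v$ these cost at most $kt\epsilon N=o(N)$ dimensions.

The resulting subspace $D''$ is graded, and $|D'|\le|D''|+o(N)$. For each $\eta\in D''$, its part $\eta^c$ of color $c$ lies in $V_c\otimes(J/\bar J^c)^*$.

If $W_1\subseteq V_c$ and $W_2\subseteq V_{c'}$ with $c\ne c'$, then $\bar J^{c'}=J$ and $\eta=\eta^{c'}$. So $D''=0$, which proves \eqref{eq:second} with $\theta=0$.

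\underline{Separating the colors}: In general $w_l$ mixes the colors, and $w_l(\eta)=\sum_cw_l(\eta^c)$. For $c'\ne c$, the term $w_l(\eta^{c'})$ vanishes on $J^c$. Since the sum vanishes on $\alpha_lJ^c\subseteq J^c$, so does $w_l(\eta^c)$. As $J=J^c+\bar J^c$, it follows that
\[w_l(\eta^c)\in\bigl(J/(\bar J^c+\alpha_lJ)\bigr)^*\qquad\text{for all }l\text{ and }c.\]
There is a basis of $V_c^*$ made of at most $N/k$ of the restrictions $w_l|_{V_c}$ and at most $\dim Z$ other forms. The element $\eta^c$ is determined by its contractions with this basis. By Lemma~\ref{lem:exact}(2) and \eqref{eq:hom},
\[|D''|\le\sum_{c=1}^k\Bigl(\frac Nk(1-\mu)\,|J/\bar J^c|+\frac{4N}{\sqrt\kappa}+\dim Z\Bigr).\]
Finally, the map $J\to\bigoplus_cJ/\bar J^c$ is onto, because $J^c$ maps onto the $c$-th summand and to zero in the others. So $\sum_c|J/\bar J^c|\le|J|$, and \eqref{eq:second} follows.
\end{proof}

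\subsection{Combining the Bounds}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Both claimed bounds are at most $2N$, so we may assume that there are at most $2N$ products. Fix $0<\gamma<1/4$, and fix $\kappa$ with $4(k+1)/\sqrt\kappa\le\gamma^2/2$. Let $m$ and $j$ be large and apply Lemma~\ref{lem:normal}, so that $\codim W\le\gamma N$ and $\dim Z<\gamma N$.

If $|K(W_1)|_\mu\ge\gamma N$, then \eqref{eq:first} gives $|J|_\mu\ge\gamma-o(1)$. Dividing \eqref{eq:second} by $|J|_\mu$, we get for $0<\mu\le1/2$ that
\begin{equation}\label{eq:dichotomy}
|K(W_1)|_\mu\ge\gamma N\quad\Longrightarrow\quad|K(W_2)|_{1-\mu}\le(\theta+\gamma)N.
\end{equation}
Also, $|K(Y)|_\mu$ is continuous in $\mu$, and $|K(Y)|_0=\dim(Y\cap Z)<\gamma N$.

\underline{(1)}: Take $W_1=W_2=W$ and $I=[2r]$. If $|K(W)|_{1/2}\le\gamma N$, then Lemma~\ref{lem:sylvester} at $\mu=1/2$ gives $r\ge(2-4\gamma)N$. Otherwise there is $\mu\in(0,1/2)$ with $|K(W)|_\mu=\gamma N$. Then Lemma~\ref{lem:sylvester} and \eqref{eq:dichotomy} give
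\begin{align*}
\frac{2r}N&\ge\frac{1-2\gamma}{1-\mu}+\frac{1-2\gamma-(1-\mu)/k}{\mu}
=\frac{1-2\gamma}{1-\mu}+\frac{1-1/k-2\gamma}{\mu}+\frac1k\\
&\ge\Bigl(\sqrt{1-2\gamma}+\sqrt{1-1/k-2\gamma}\Bigr)^2+\frac1k,
\end{align*}
where the last step is the Cauchy--Schwarz inequality. As $\gamma\to0$, the last expression tends to $2+2\sqrt{1-1/k}$. Since $\gamma$ was arbitrary, (1) follows in both cases.

\underline{(2)}: Now $k=2$, each $f_l$ involves only color 1, and each $g_l$ only color 2. Take $W_c=W\cap V_c$, which has dimension at least $(1/2-\gamma)N$. Lemma~\ref{lem:sylvester} applies with $|I|=r$ to the pair $(W_1,W_2)$ in either order.

If both $|K(W_c)|_{1/2}\le\gamma N$, put $\mu=1/2$. Otherwise one of the two, say $W_1$, has $|K(W_1)|_\mu=\gamma N$ for some $\mu\in(0,1/2)$. Then \eqref{eq:dichotomy} with $\theta=0$ gives $|K(W_2)|_{1-\mu}\le\gamma N$. In both cases
\[r\ge\Bigl(\frac12-2\gamma\Bigr)N\Bigl(\frac1{1-\mu}+\frac1\mu\Bigr)\ge(2-8\gamma)N.\]
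As $N=2mb$, this proves (2).
\end{proof}

\begin{thebibliography}{99}
\bibitem{aft} B. Alexeev, M. Forbes and J. Tsimerman, \emph{Tensor rank: some lower and upper bounds}, CCC 2011. arXiv:1102.0072.
\bibitem{bl} G. Bergman and H. Lenstra, \emph{Subgroups close to normal subgroups}, J. Algebra 127 (1989).
\bibitem{blaser} M. Bl\"aser, \emph{Lower bounds for the multiplicative complexity of matrix multiplication}, Comput. Complexity 8 (1999).
\bibitem{bd} M. Brown and D. Dobkin, \emph{An improved lower bound on polynomial multiplication}, IEEE Trans. Comput. 29 (1980).
\bibitem{bcs} P. B\"urgisser, M. Clausen and M. A. Shokrollahi, \emph{Algebraic Complexity Theory}, Springer, 1997.
\bibitem{dm} H. Derksen and V. Makam, \emph{Explicit tensors of border rank at least $2d-2$ in $K^d\otimes K^d\otimes K^d$ in arbitrary characteristic}, arXiv:1709.06131.
\bibitem{ds} Z. Dvir and A. Shpilka, \emph{Towards dimension expanders over finite fields}, Combinatorica 31 (2011).
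\bibitem{egow} K. Efremenko, A. Garg, R. Oliveira and A. Wigderson, \emph{Barriers for rank methods in arithmetic complexity}, ITCS 2018. arXiv:1710.09502.
\bibitem{kp} D. Kazhdan and A. Polishchuk, \emph{Almost invariant subspaces and operators}, preprint, 2021.
\bibitem{l14} J. M. Landsberg, \emph{New lower bounds for the rank of matrix multiplication}, SIAM J. Comput. 43 (2014).
\bibitem{l15} J. M. Landsberg, \emph{Nontriviality of equations and explicit tensors in $\mathbb{C}^m\otimes\mathbb{C}^m\otimes\mathbb{C}^m$ of border rank at least $2m-2$}, J. Pure Appl. Algebra 219 (2015).
\bibitem{lm} J. M. Landsberg and M. Micha\l ek, \emph{Towards finding hay in a haystack: explicit tensors of border rank greater than $2.02m$ in $\mathbb{C}^m\otimes\mathbb{C}^m\otimes\mathbb{C}^m$}, Theory Comput. 21 (2025), article 13.
\bibitem{lo} J. M. Landsberg and G. Ottaviani, \emph{New lower bounds for the border rank of matrix multiplication}, Theory Comput. 11 (2015).
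\bibitem{lt} J. M. Landsberg and Z. Teitler, \emph{On the ranks and border ranks of symmetric tensors}, Found. Comput. Math. 10 (2010).
\bibitem{lovitz} B. Lovitz, \emph{Explicit tensors beyond the linear flattening barrier}, arXiv:2610.08504.
\bibitem{mcd} C. McDiarmid, \emph{On the method of bounded differences}, Surveys in Combinatorics, 1989.
\bibitem{raz} R. Raz, \emph{Tensor-rank and lower bounds for arithmetic formulas}, J. ACM 60 (2013).
\bibitem{strassen} V. Strassen, \emph{Vermeidung von Divisionen}, J. Reine Angew. Math. 264 (1973).
\bibitem{weitz} B. Weitz, \emph{An improvement on ranks of explicit tensors}, arXiv:1102.0580.
\bibitem{winograd} S. Winograd, \emph{A new algorithm for inner product}, IEEE Trans. Comput. 17 (1968).
\end{thebibliography}

\appendix

\section{Proofs for Section~\ref{sect:local}}\label{app:local}

We use the bounded differences inequality~\cite{mcd}. It states that if $f:\{0,1\}^j\to\mathbb{R}$ changes by at most 1 when one bit changes, then each of the events $f\ge\mathbb{E}f+s$ and $f\le\mathbb{E}f-s$ has probability at most $\exp(-2s^2/j)$. Let $f$ be the Hamming distance to a set of density at least $j^{-2}$. The lower tail gives $\mathbb{E}f\le\sqrt{j\ln j}$. The upper tail then shows that all but a $j^{-2}$ fraction of the cube is within distance $\rho=\lceil2\sqrt{j\ln j}\rceil$ of the set.

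\begin{proof}[Proof of Lemma~\ref{lem:expand}]
\underline{A step with little growth}: Order $\{0,1\}^j$ lexicographically. Let $P_e(z)\subseteq P$ be the space of coefficients of $e_z$ in those elements of $U^{(e)}$ that are supported on strings $\le z$. Then $\dim U^{(e)}=\sum_z\dim P_e(z)$. An elementary matrix preserves the order of the basis vectors that it does not kill. Hence $P_e(z)\subseteq P_{e+1}(z')$ whenever $z$ and $z'$ differ in at most one bit.

Let $\nu(e)$ be the largest integer such that $\{z:\dim P_e(z)\ge\nu(e)\}$ has density at least $j^{-2}$. By this definition and the concentration bound above,
\[\dim U^{(e)}\le(\nu(e)+t/j^2)b,\qquad\dim U^{(e+\rho)}\ge(\nu(e)-t/j^2)b.\]
The function $\nu$ is non-decreasing with values in $\{0,\ldots,t\}$. So some $e_0\le t(\rho+1)$ has $\nu(e_0)=\nu(e_0+\rho+1)$. Put $e=e_0+\rho$, which is at most $E$ for large $j$, and put $Y=U^{(e)}$. Then
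\[\dim Y^{(1)}-\dim Y\le2tb/j^2.\]

\underline{A nearby invariant subspace}: Let $G\subseteq\mathrm{GL}_2(\F)$ be a finite group that spans the $2\times2$ matrices. We may take $\mathrm{GL}_2(\F_2)$ in characteristic 2, and the signed permutation matrices otherwise. The group $G^j$ acts on $H$ by Kronecker products, and these span all linear maps on $H$. If $g\in G^j$ acts on one tensor factor only, then $gY\subseteq Y^{(1)}$, so $\dist(Y,gY)\le4tb/j^2$. By the triangle inequality, $\dist(Y,gY)\le4tb/j$ for every $g\in G^j$.

For a subspace $X\subseteq H\otimes P$, let $F(X)$ be the average of $\dist(X,gY)$ over $g\in G^j$. The function $X\mapsto\dim(X+gY)$ is submodular and $X\mapsto\dim X$ is modular, so
\[F(X+X')+F(X\cap X')\le F(X)+F(X').\]
The minimizers of $F$ are thus closed under sums, and there is a unique largest minimizer $X$. Since $F$ is $G^j$-invariant, so is $X$. It follows that $X=H\otimes P_0$ for some $P_0$, and that
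\[\dist(X,Y)=F(X)\le F(Y)\le4tb/j.\]

\underline{Invariance of $P_0$}: If $1\otimes\psi$ preserves $U$, then it preserves $Y$, and so it maps $X\cap Y$ into $Y$. Therefore
\[b\cdot\dim\frac{P_0+\psi P_0}{P_0}\le\dim\frac X{X\cap Y}+\dim\frac{X+Y}X=\dist(X,Y)<b\]
for $j>4t$. Hence $\psi P_0\subseteq P_0$.
\end{proof}

\section{Proofs for Section~\ref{sect:ext}}\label{app:ext}

Weights without a subscript are taken at $\mu$.

\begin{proof}[Proof of Lemma~\ref{lem:exact}]
Multiplication by $\alpha$ raises degrees by one and maps $J$ onto $\alpha J$ with kernel $J\cap\alpha\Lambda$. So $(1-\mu)|\alpha J|=\mu(|J|-|J\cap\alpha\Lambda|)$, which rearranges to
\begin{equation}\label{eq:weights}
|\alpha J|=\mu|J|-\mu h_\alpha(J),\qquad|J\cap\alpha\Lambda|=\mu|J|+(1-\mu)h_\alpha(J).
\end{equation}

\underline{(1)}: Let $\alpha_1,\ldots,\alpha_\kappa$ be a basis of $\Lambda_1$, and order its monomials lexicographically. Choose a basis of $J_p$ with distinct leading monomials. The members whose leading monomial omits $\alpha_i$ still have distinct leading monomials after multiplication by $\alpha_i$. So $\dim(J_p\cap\alpha_i\Lambda)$ is at most the number of leading monomials that contain $\alpha_i$. The average of this number over $i$ is $(p/\kappa)\dim J_p$. Since $\dim J_p\le\binom\kappa p$, the average of $|J\cap\alpha_i\Lambda|$ is at most
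\[\mu|J|+\sum_p\binom\kappa p\mu^p(1-\mu)^{\kappa-p}\Bigl|\frac p\kappa-\mu\Bigr|\le\mu|J|+\frac1{2\sqrt\kappa},\]
by the variance of the binomial distribution. Now use \eqref{eq:weights} and $1-\mu\ge1/2$.

\underline{(2)}: We have $|J'+\alpha J|\ge|J'|+|\alpha J|-|J'\cap\alpha\Lambda|$. Substitute \eqref{eq:weights} for the last two terms and subtract from $|J|$.
\end{proof}

The last proof rests on the standard fact that the tensor product of a $\Lambda$-module with a free module is free.

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
For a finite-dimensional graded left $\Lambda$-module $X$, put
\[\Omega(X)=(Y^*\otimes X)\Big/\sum_lw_l\otimes\alpha_lX.\]
Then $D=\Omega(J)^*$. The product identifies $\Lambda_p^*$ with $\Lambda_{\kappa-p}$, and this identifies $\Omega(\Lambda)_p^*$ with $K_{\kappa-p}$. So it suffices to show that $|\Omega(J)|\ge|J|\,|\Omega(\Lambda)|$.

For a submodule $X'\subseteq X$, the sequence $\Omega(X')\to\Omega(X)\to\Omega(X/X')\to0$ is exact. Writing $[X]=\sum_p(\dim X_p)\zeta^p$ with $\zeta=\mu/(1-\mu)$, we obtain
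\begin{equation}\label{eq:subadd}
[\Omega(X)]\le[\Omega(X')]+[\Omega(X/X')].
\end{equation}

Take $X=\Lambda\otimes J$, graded by total degree, and let $\alpha\in\Lambda_1$ act by
\[\alpha\cdot(\omega\otimes x)=\alpha\omega\otimes x+(-1)^{\deg\omega}\,\omega\otimes\alpha x.\]
Each $\alpha$ acts with square zero, so this defines a $\Lambda$-module. For homogeneous $\omega$, the element $\omega\cdot(1\otimes x)$ equals $\omega\otimes x$ plus terms of lower degree in the first factor. So $X$ is free on any homogeneous basis of $1\otimes J$, and $[\Omega(X)]=[J]\,[\Omega(\Lambda)]$.

On the other hand, $X$ is filtered by the submodules $\Lambda_{\ge i}\otimes J$. The $i$-th quotient consists of $\binom\kappa i$ copies of $J$, shifted by $i$, with the action of $\Lambda_1$ multiplied by $(-1)^i$. This sign does not affect $\Omega$. So \eqref{eq:subadd} gives
\[[J]\,[\Omega(\Lambda)]\le(1+\zeta)^\kappa[\Omega(J)].\]
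The weight of a space graded in degrees $0,\ldots,\kappa$ is its bracket divided by $(1+\zeta)^\kappa$. Dividing by $(1+\zeta)^{2\kappa}$ therefore gives the claim.
\end{proof}

\end{document}
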